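\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tup}{\operatorname{Tup}}
\newcommand{\ba}{\bar a}
\newcommand{\bb}{\bar b}
\newcommand{\vphi}{\varphi}
\newcommand{\eqplus}{{=^+}}
\newcommand{\iso}[1]{{\cong_{#1}}}

\begin{document}
\begin{center}
{\LARGE\bf On the Borel equivalence relations arising\\[0.5ex] from complete first order theories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
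\end{center}

\begin{abstract}
\noindent For a complete first order theory $T$ in a countable language, let $\iso{T}$ be the isomorphism relation on its countable models. We construct theories for which $\iso{T}$ is Borel bireducible with $E_0$, with the universal countable Borel equivalence relation $E_\infty$, or with $E_0^\N$. We also obtain continuum many theories whose isomorphism relations are essentially countable and pairwise incomparable. This answers the question of Hjorth and Kechris whether $\iso{T}$ can be essentially countable without being smooth. In particular, $\iso{T}$ can lie strictly between equality of reals and equality of countable sets of reals. The examples come from a single construction, which applies to every class of relational structures axiomatized by universal sentences of $L_{\omega_1\omega}$.
\end{abstract}

\section{Introduction}

Following Friedman and Stanley \cite{FS}, one measures the difficulty of classifying the countable models of a theory $T$ by the position of the isomorphism relation $\iso{T}$ in the Borel reducibility order $\leq_B$. The simplest relations are the \emph{smooth} ones, which reduce to the equality relation $\Delta$ on $2^\N$. A natural next benchmark is the equality $\eqplus$ of countable sets of reals. There are many relations strictly between these two. They include the relation $E_0$ of eventual equality on $2^\N$, its power $E_0^\N$, the universal countable Borel equivalence relation $E_\infty$ and, by \cite{AK}, continuum many pairwise incomparable countable Borel equivalence relations.

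Such intermediate relations are common for sentences of $L_{\omega_1\omega}$. Hjorth and Kechris \cite{HK} characterized the sentences whose isomorphism relation is \emph{essentially countable}, i.e.\ reducible to a countable Borel equivalence relation. Examples are finitely generated groups, connected locally finite graphs and torsion-free abelian groups of finite rank. Each of these classes is defined by a finiteness condition that is lost in elementary extensions. Hjorth and Kechris asked which Borel equivalence relations arise from first order theories and, in particular, whether $\iso{T}$ can be essentially countable but not smooth (see \cite{Ma}). Even the existence of a complete theory with
\begin{equation}\label{eq.between}
\Delta \;<_B\; \iso{T} \;<_B\; \eqplus
\end{equation}
remained open. This problem was recently posed again by Gao \cite[Section 11]{Open}, who lists $E_0$, $E_\infty$ and $E_0^\N$ as the natural candidates.

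Earlier work excluded large classes of theories. Marker \cite{Ma} showed that $\eqplus \leq_B \iso{T}$ whenever the complete theory $T$ has uncountably many types. By the work of Rast and Sahota \cite{RS}, no o-minimal theory satisfies \eqref{eq.between}. Rast \cite{Ra} proved the same for linear orders with unary predicates.

We answer both existence questions positively, and show that all three candidates occur. Below, $E_{\infty T}$ is the universal treeable countable Borel equivalence relation.

\begin{theorem}\label{thm.examples}
Each of the equivalence relations
$$E_0 \; , \quad E_{\infty T} \; , \quad E_\infty \; , \quad E_0^\N \; , \quad E_\infty^\N$$
is Borel bireducible with the isomorphism relation of a complete first order theory in a countable language.

There also exist continuum many such theories whose isomorphism relations are essentially countable and pairwise incomparable under $\leq_B$.
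\end{theorem}

We deduce this from a general result. A \emph{universal class} is the class of countable models, in a countable relational language, of countably many sentences $\forall \bar x \, \psi(\bar x)$ with $\psi$ a quantifier free formula of $L_{\omega_1\omega}$ (see Definition \ref{def.universal}). Such a sentence can express, for instance, that any two elements are at finite distance.

\begin{theorem}\label{thm.main}
For every universal class $\cK$, there is a complete first order theory $T$ in a countable language, with only countably many types, such that
$$\iso{\cK} \;\leq_B\; \iso{T} \;\leq_B\; \Delta \times \iso{\cK} \; .$$
\end{theorem}

The construction builds on two classical theories with finitely many countable models. The first is Ehrenfeucht's dense order with constants $c_0 < c_1 < \cdots$ (see \cite{Va}). In one of its models, the constants have a least upper bound $\xi$. The type of $\xi$ is that of any other upper bound, but every element below $\xi$ is bounded by some $c_k$. This supplies the finiteness condition that first order logic cannot express. The second is Peretyat'kin's dense tree with an increasing sequence of constants \cite{Pe}. We place infinitely many such trees $B_n$ over Ehrenfeucht's order. The constants of $B_n$ may have a least upper bound $\lambda_n$, and this can only happen at height $\xi$.

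To every node of $B_n$ we attach a partial map from a layer $X_n$ to a layer $X_{n+1}$. The maps attached to the nodes $\lambda_n$ form a direct system, and the finiteness below $\xi$ forces its limit to be a member of $\cK$. A type involves only finitely many of the $\lambda_n$, so it does not see this limit. Extension axioms in the style of Fra\"{\i}ss\'{e} make the rest of the model homogeneous. The theory is defined in Section \ref{sec.theory} and its countable models are classified in Section \ref{sec.classification}. Theorem \ref{thm.examples} is proved in Section \ref{sec.examples}.

We do not determine all Borel equivalence relations of the form $\iso{T}$. In particular, we do not know whether every non-smooth countable Borel equivalence relation occurs up to bireducibility. Also, our theories define a dense linear order, so they leave open whether a stable theory can satisfy \eqref{eq.between}.

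\section{Preliminaries}

Let $E$ and $F$ be equivalence relations on standard Borel spaces. We write $E \leq_B F$ if there is a Borel map $g$ such that $x \mathrel{E} x'$ if and only if $g(x) \mathrel{F} g(x')$. We write $E \sim_B F$ if $E \leq_B F \leq_B E$. See \cite{Ga} for background.

For a theory $T$, the relation $\iso{T}$ is defined on the space of models of $T$ with universe $\N$. For a class $\cK$ of countable structures, $\iso{\cK}$ is defined on the space of members of $\cK$ whose universe is $\N$ or a finite, possibly empty, initial segment of $\N$.

\subsection*{Universal classes and their codes}

By a \emph{tuple} we always mean a non-empty finite sequence \emph{without repetitions}. The set of tuples from a set $A$ is denoted by $\Tup(A)$.

\begin{definition}\label{def.universal}
Let $L$ be a countable set of relation symbols of positive arity. An isomorphism invariant class $\cK$ of countable $L$-structures is called \emph{universal} if the following holds.
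\begin{itemize}
\item A countable structure belongs to $\cK$ if and only if all its non-empty finite substructures do.
\item For every $k \geq 1$, the set $D_k$ of members of $\cK$ with universe $\{0,\ldots,k-1\}$ is Borel in the compact space of $L$-structures on this set.
\end{itemize}
\end{definition}

The next lemma replaces the Borel conditions $D_k$ by closed ones.

\begin{lemma}\label{lemma.codes}
Let $\cK$ be a universal class. One can assign to every $S \in \cK$, in a Borel way, a map $f_S : \Tup(S) \to \N^\N$ with the properties below. A map of the form $f_S$ is called a \emph{code} on the universe of $S$.
\begin{enumerate}
\item An injection $\theta : S \to S'$ is an embedding if and only if $f_{S'}(\theta \ba) = f_S(\ba)$ for all tuples $\ba$.
\item For every finite set $F$, the codes on $F$ form a closed subset of $(\N^\N)^{\Tup(F)}$.
\item If $A$ is countable and $f : \Tup(A) \to \N^\N$ restricts to a code on every finite subset of $A$, then $f$ is a code on $A$.
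\end{enumerate}
\end{lemma}
\begin{proof}
Every Borel subset of a Polish space is a continuous bijective image of a closed subset of $\N^\N$, see \cite[Theorem 13.7]{Ke}. Choose closed sets $C_k \subset \N^\N$ and continuous bijections $\rho_k : C_k \to D_k$. Their inverses are Borel. A tuple $\ba$ of length $k$ pulls $S$ back to a structure $\ba^* S \in D_k$. Put $f_S(\ba) = \rho_k^{-1}(\ba^* S)$. Then (1) is clear.

Let $\ba$ enumerate a set $F$ with $k \geq 1$ elements. The tuples from $F$ are the $\ba \circ \sigma$, where $\sigma : \{0,\ldots,l-1\} \to \{0,\ldots,k-1\}$ is injective and $l \geq 1$. A map $f$ is a code on $F$ if and only if, for all such $\sigma$,
$$f(\ba \circ \sigma) \in C_l \quad\text{and}\quad \rho_l(f(\ba \circ \sigma)) = \sigma^* \rho_k(f(\ba)) \; .$$
These conditions are closed, which proves (2). In (3), the structures coded on the finite subsets of $A$ are compatible by (1). Their union belongs to $\cK$ and has code $f$.
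\end{proof}

\subsection*{Trees over a linear order}

Let $J$ be a linear order. A \emph{tree over $J$} is a set $B$ with a height function $h : B \to J$ and with \emph{restrictions} $\beta|y \in B$, defined for $\beta \in B$ and $y \in J$ with $y \leq h(\beta)$. We require that
$$h(\beta|y) = y \; , \qquad \beta|h(\beta) = \beta \; , \qquad (\beta|y)|z = \beta|z \quad (z \leq y) \; ,$$
and that for all $\beta,\gamma \in B$ there is a largest $y$ with $\beta|y = \gamma|y$. This largest common restriction is the \emph{meet} $\beta \wedge \gamma$. We write $\gamma \preceq \beta$ when $\gamma$ is a restriction of $\beta$. It follows from the definition that
\begin{gather}
(\beta|y) \wedge \gamma = (\beta \wedge \gamma) \,|\, \min\{y, h(\beta \wedge \gamma)\} \; , \label{eq.meet1}\\
h(\eta \wedge \gamma) < h(\gamma \wedge \zeta) \quad\Longrightarrow\quad \eta \wedge \zeta = \eta \wedge \gamma \; . \label{eq.meet2}
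\end{gather}

\section{The first order theory of a universal class}\label{sec.theory}

Fix a universal class $\cK$ and codes as in Lemma \ref{lemma.codes}. In this section we define the theory $T$, associate a structure $S(M) \in \cK$ with every countable model $M$ of $T$, and show that every member of $\cK$ arises in this way.

The language has pairwise disjoint unary predicates $Y$, $B_n$ and $X_n$, $n \in \N$. We call the elements of $Y$ \emph{heights}, those of $B_n$ \emph{nodes} and those of $X_n$ \emph{points}. An element satisfying none of these predicates is called \emph{spare}; it takes part in no relation. The partial functions below are represented by their graphs. The basic axioms are the following.

\begin{itemize}
\item[(A1)] $Y$ is a dense linear order without a greatest element. It has constants $c_0 < c_1 < \cdots$, and $c_0$ is its least element.
\item[(A2)] $B_n$ is a tree over $\{y \in Y \mid y > c_n\}$. It has constants $s_{n,k}$, $k > n$, satisfying $h(s_{n,k}) = c_k$ and $s_{n,k} \preceq s_{n,k+1}$.
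\item[(A3)] Every point $a$ has a height $h(a) > c_0$. Denote by $X_n^y$ the set of points of $X_n$ of height $y$. A tuple from $X_n^y$ of length at most $n$ is called a \emph{simplex}. Every simplex $\ba$ of $X_n^y$ has \emph{labels}
$$t(\ba), \; e_0(\ba), \; \ldots \; , \; e_{n-1}(\ba) \; \in Y \; ,$$
all of which are strictly smaller than $y$.
\end{itemize}

One should think of the $e_i(\ba)$ as a proposed beginning of the code of $\ba$, and of $t(\ba)$ as a deadline after which this proposal is checked.

\begin{definition}\label{def.legal}
A simplex $\ba$ of $X_n^y$ is \emph{correct} if there is a code $f$ on the set $F$ of its entries such that
\begin{equation}\label{eq.correct}
\min\{e_i(\bb), c_n\} = c_{\min\{f(\bb)(i),\, n\}} \quad\text{for all}\;\; \bb \in \Tup(F) \;\;\text{and}\;\; i < n \; .
\end{equation}
A partial map $p$ from $X_n^y$ to $X_{n+1}^y$ is \emph{legal} if the following holds for every simplex $\ba$ on whose entries $p$ is defined and injective.
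\begin{itemize}
\item[(L1)] $t(p \ba) \leq t(\ba)$.
\item[(L2)] If $t(\ba) \leq c_n$, then $\ba$ is correct, $t(p\ba) = c_0$ and $e_i(p\ba) = e_i(\ba)$ for all $i < n$.
\end{itemize}
\end{definition}

For fixed $n$, there are only finitely many possible systems of right hand sides in \eqref{eq.correct}. So correctness and legality are first order conditions. The last basic axiom is
\begin{itemize}
\item[(A4)] For every node $\beta \in B_n$ of height $y$, we are given a legal partial map $\pi_\beta$ from $X_n^y$ to $X_{n+1}^y$.
\end{itemize}
Here $\pi_\beta(a) = b$ is a ternary relation in $\beta,a,b$, with one symbol for every $n$.

The theory $T$ consists of (A1)--(A4) and the following extension axioms. These are schemes, with finitely many first order sentences for every $n$ and every size of the finite data.

\begin{itemize}
\item[(E1)] Let $y > c_0$, let $P \subset X_n^y$ be finite and let $\beta_1,\ldots,\beta_r \in B_n$, $r \geq 0$, be distinct nodes of height $y$. Adjoin a formal point $*$ to $P$. Assign labels smaller than $y$ to the simplices of $P \cup \{*\}$ that contain $*$. For every $j$, either declare $\pi_{\beta_j}(*)$ undefined or give it a value in $X_{n+1}^y$. Suppose that the resulting $r$ partial maps on $P \cup \{*\}$ are legal. Then some point $a \in X_n^y \setminus P$ satisfies all these specifications in place of $*$.

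\item[(E2)] Let $\beta \in B_n$ have height $\delta$, let $y > \delta$ and let $G \subset B_n$ be finite. For finitely many heights $z \in (\delta,y]$, let $P_z \subset X_n^z$ be finite and let $p_z$ be a legal partial map from $X_n^z$ to $X_{n+1}^z$ with domain contained in $P_z$. Then there is a node $\eta \succeq \beta$ of height $y$ such that $h(\eta \wedge \gamma) \leq \delta$ for all $\gamma \in G$, and such that, for each of these $z$, the restriction of $\pi_{\eta|z}$ to $P_z$ equals $p_z$ as a partial map.
\end{itemize}

Let $M$ be a countable model of $T$. A height is \emph{finite} if it is smaller than some $c_k$, and \emph{infinite} otherwise. We say that $M$ is of
\begin{itemize}
\item \emph{kind $0$} if it has no infinite heights,
\item \emph{kind $1$} if it has a least infinite height, which we denote by $\xi$,
\item \emph{kind $2$} if it has infinite heights, but no least one.
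\end{itemize}
A node $\beta \in B_n$ is a \emph{limit node} if $s_{n,k} \preceq \beta$ for all $k > n$. Put
$$I(M) = \{ n \in \N \mid B_n \;\text{contains a limit node}\,\} \; .$$

Suppose that $M$ is of kind $1$ and that $n \in I(M)$. The restriction of a limit node to height $\xi$ is a limit node. The meet of two limit nodes of $B_n$ has infinite height, and thus height at least $\xi$. So $B_n$ contains exactly one limit node of height $\xi$. We denote it by $\lambda_n$.

A \emph{thread} is a sequence $(a_n)_{n \geq m}$ of points $a_n \in X_n^\xi$ such that, for all $n \geq m$, we have $n \in I(M)$ and $\pi_{\lambda_n}(a_n) = a_{n+1}$. Two threads are either disjoint or eventually equal. In the second case, we say that they have the same \emph{germ}. Let $S(M)$ be the countable set of germs. Models of kind $0$ or $2$ have, by convention, no threads, and for them $S(M)$ is the empty structure.

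\begin{lemma}\label{lemma.germs}
There is a unique code $f$ on $S(M)$ with the following property. Let $F \subset S(M)$ be finite and choose a thread for every germ in $F$. For $\ba \in \Tup(F)$, denote by $\ba_n$ the tuple of $n$-th terms of the corresponding threads. Then there is an $N$ such that for all $n \geq N$ and $\ba \in \Tup(F)$,
\begin{equation}\label{eq.canonical}
t(\ba_n) = c_0 \qquad\text{and}\qquad e_i(\ba_n) = c_{f(\ba)(i)} \quad\text{for all}\;\; i < n \; .
\end{equation}
\end{lemma}
\begin{proof}
Fix a non-empty $F$ and $\ba \in \Tup(F)$. For all large $n$, the tuple $\ba_n$ is a simplex, which $\pi_{\lambda_n}$ maps injectively to $\ba_{n+1}$. By (L1), the sequence $t(\ba_n)$ is non-increasing. Its terms are smaller than $\xi$ and hence finite. So $t(\ba_n) \leq c_n$ for some $n$. By (L2), all later terms equal $c_0$.

Choose $N$ such that $t(\ba_n) = c_0$ for all $n \geq N$ and all of the finitely many $\ba \in \Tup(F)$. By (L2), the height $e_i(\ba_n)$ does not depend on $n \geq \max\{N,i+1\}$. Denote it by $v(\ba,i)$. It is finite, because it is smaller than $\xi$.

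Again by (L2), the simplices $\ba_n$, $n \geq N$, are correct. Apply this to an enumeration of $F$. We get codes $f_n$ on $F$ such that
$$\min\{v(\ba,i), c_n\} = c_{\min\{f_n(\ba)(i),\, n\}} \quad\text{for all}\;\; \ba \in \Tup(F) \;\;\text{and}\;\; i < n \; .$$
For fixed $\ba$ and $i$, we have $v(\ba,i) < c_n$ when $n$ is large, and then $v(\ba,i) = c_{f_n(\ba)(i)}$. So the $f_n$ converge to a map $f$ satisfying \eqref{eq.canonical}. By Lemma \ref{lemma.codes}(2), $f$ is a code on $F$.

By \eqref{eq.canonical}, the sequence $f(\ba)$ is determined by $\ba$. It depends neither on $F$ nor on the choice of threads. The lemma now follows from Lemma \ref{lemma.codes}(3).
\end{proof}

From now on, we regard $S(M)$ as the member of $\cK$ with code $f$. The kind of $M$, the set $I(M)$ and the isomorphism type of $S(M)$ are isomorphism invariants of $M$.

\begin{proposition}\label{prop.existence}
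There is a Borel map $S \mapsto M_S$ that assigns to every $S \in \cK$ a countable model of $T$ of kind $1$, without spare elements, such that $I(M_S) = \N$ and $S(M_S) \cong S$. In particular, $T$ is consistent.
\end{proposition}
\begin{proof}
Take $Y = \Q \cap [0,+\infty)$ and $c_k = k/(k+1)$, so that $\xi = 1$. To begin with, let $B_n$ consist of one node $\lambda_n$ of height $1$ and its restrictions, with $s_{n,k} = \lambda_n|c_k$. Let $X_n = X_n^1$ be a copy of $S$, with labels $t(\ba) = c_0$ and $e_i(\ba) = c_{f_S(\ba)(i)}$. Let $\pi_{\lambda_n}$ be the identity map between the copies of $S$, and let the other maps $\pi_\beta$ be empty. This structure satisfies (A1)--(A4).

We show that, in any structure satisfying (A1)--(A4) with this order $Y$, an instance of (E1) or (E2) can be met by adding elements. The structure on the old elements, including the domains of the partial maps, will not change.

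For (E1), add one point $a$ to $X_n^y$, with the prescribed values $\pi_{\beta_j}(a)$ and the prescribed labels on the simplices of $P \cup \{a\}$. Leave $\pi_\beta(a)$ undefined for all other nodes $\beta$. It remains to label the simplices $\ba$ that contain $a$ and are not contained in $P \cup \{a\}$. Put $e_i(\ba) = c_0$. If $r = 0$, put $t(\ba) = c_0$. If $r \geq 1$, then $y > c_n$, and we let $t(\ba)$ be the maximum of $(c_n + y)/2$ and of the heights $t(\pi_{\beta_j} \ba)$, taken over those $j$ for which $\pi_{\beta_j}$ is defined and injective on $\ba$. Then $c_n < t(\ba) < y$. So (L1) holds for these simplices and (L2) is vacuous. For the simplices of $P \cup \{a\}$, both conditions hold by the hypothesis of (E1). Hence all maps remain legal.

For (E2), add a new branch above $\beta$, with one node $\eta|z$ for every $z \in Y \cap (\delta,y]$. Its nodes meet every old node $\gamma \in B_n$ in $\beta \wedge \gamma$. Put $\pi_{\eta|z} = p_z$ for the specified heights $z$, and let the maps of the other new nodes be empty.

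Using a fixed bookkeeping, we treat all instances in a sequence of such steps. The union $M_S$ is a model of $T$ of kind $1$ with $I(M_S) = \N$. Each step is explicit in terms of $f_S$. So, after enumerating the universe, we get a Borel map $S \mapsto M_S$.

The image under $\pi_{\lambda_n}$ of an added point is either undefined or a point that existed at an earlier step. So every thread eventually runs through the original copies of $S$. It follows that $S(M_S) \cong S$.
\end{proof}

\section{Classification of the countable models}\label{sec.classification}

We prove that the invariants of the previous section, together with the number of spare elements, determine a countable model. Theorem \ref{thm.main} is deduced at the end of the section.

\begin{theorem}\label{thm.classification}
Two countable models $M$ and $M'$ of $T$ are isomorphic if and only if they are of the same kind, have the same number of spare elements, and satisfy $I(M) = I(M')$ and $S(M) \cong S(M')$.
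\end{theorem}

Assume that these invariants agree, and fix an isomorphism $\theta : S(M) \to S(M')$. The spare elements can be matched by any bijection, so we disregard them.

By a \emph{substructure} of $M$ we mean a subset $U$ that contains the constants and is closed under all partial operations: heights, restrictions to heights in $U$, meets, labels of simplices, and the maps $\pi_\beta$ with $\beta \in U$. Isomorphisms between substructures preserve these operations and their domains. The \emph{core} of $M$ consists of the constants $c_k$ and $s_{n,k}$ and, if $M$ is of kind $1$, of $\xi$ and the nodes $\lambda_n$, $n \in I(M)$. It is a substructure without points. The cores of $M$ and $M'$ are canonically isomorphic.

\begin{definition}\label{def.matching}
A substructure $U$ is \emph{finitary} if it contains the core and
\begin{itemize}
\item[(a)] $U$ contains only finitely many heights other than the $c_k$,
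\item[(b)] there is a finite set $H$ of nodes of $U$ such that every node of $U$ is a restriction of a node in $H$ or in the core,
\item[(c)] there are finitely many threads contained in $U$ that cover all but finitely many points of $U$.
\end{itemize}
A \emph{matching} is an isomorphism $\vphi : U \to U'$ between finitary substructures of $M$ and $M'$ that extends the isomorphism of the cores and maps every thread in $U$ with germ $g$ to a thread with germ $\theta(g)$.
\end{definition}

Let $U$ be finitary. By (c), each set $U \cap X_n$ is finite. By (b), the set $U \cap B_n$ has only finitely many nodes of any given height. We also have the following property, which is the reason for using trees over $Y$.
\begin{itemize}
\item[(d)] For every height $y$ and all sufficiently large $n$, the set $U \cap B_n$ has no node of height $y$, with the possible exception of $\lambda_n$ when $y = \xi$.
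\end{itemize}
Indeed, if $y$ is finite, then $y \leq c_n$ for large $n$, and $B_n$ has no node of height $y$ at all. If $y$ is infinite, take $n$ so large that $H \cap B_n = \emptyset$. Among the restrictions of the core nodes of $B_n$, only $\lambda_n$ can have infinite height.

\begin{lemma}\label{lemma.extension}
For every matching $\vphi : U \to U'$ and every height, point or node of $M$, there is a matching that extends $\vphi$ and has this element in its domain.
\end{lemma}
\begin{proof}
We extend $\vphi$ several times, and keep writing $\vphi : U \to U'$ for the current matching.

{\bf Step 1: adding a height.} Let $y \in Y \setminus U$. We first find a height $y'$ of $M'$ in the corresponding cut over $U'$. If $y$ is finite, then by (a) it lies between two consecutive heights of $U$, and we use density. If $y$ lies above an infinite height of $U$, we use density or the absence of a greatest element. In the remaining case, $y$ is infinite and below all of the finitely many infinite heights of $U$. Since $U$ contains the core, $M$ is then of kind $2$. So is $M'$, and it has an infinite height below all those of $U'$.

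Let $y'$ be any height in the corresponding cut. Add to $U$ the height $y$ and all restrictions $\beta|y$ of nodes $\beta \in U$. Put
$$\vphi(y) = y' \qquad\text{and}\qquad \vphi(\beta|y) = \vphi(\beta)|y' \; .$$
Two nodes $\beta,\gamma$ of the same tree satisfy $\beta|y = \gamma|y$ if and only if $y \leq h(\beta \wedge \gamma)$. So the extension is well defined and injective. By \eqref{eq.meet1}, the new domain and range are closed under meets, and meets are preserved. The maps of the new nodes impose no conditions, because $U$ has no points of height $y$ and $U'$ has none of height $y'$. We obtain a matching. No points were added, and all new nodes are restrictions of old nodes to the new height.

{\bf Step 2: adding a point whose images are in $U$.} Let $a \in X_n^y \setminus U$. Assume that $y \in U$, and that $\pi_\beta(a) \in U$ for every $\beta \in U$ for which it is defined. Put $P = U \cap X_n^y$. By Step 1, add the finitely many labels of the simplices of $P \cup \{a\}$. This changes neither $P$ nor the finite list $\beta_1,\ldots,\beta_r$ of nodes of height $y$ in $U \cap B_n$.

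Transport by $\vphi$ the labels of the simplices containing $a$, and the values or undefinedness of the $\pi_{\beta_j}(a)$. The legality of the $\pi_{\beta_j}$ on $P \cup \{a\}$ is a statement about the order of constants and of labels that all belong to $U$. So the transported data satisfy the hypothesis of (E1) in $M'$. Let $a'$ be a witness. Then $a' \notin U'$, and $a \mapsto a'$ extends $\vphi$ to a matching on $U \cup \{a\}$. We have added no other point, and no node of height $y$.

{\bf Step 3: adding a tail of a thread.} Let $(a_n)$ be a thread of $M$, with germ $g$. If it meets $U$, then a tail of it lies in $U$, since $U$ is closed under the maps $\pi_{\lambda_n}$. Assume that it does not. Let $F$ be the finite set of germs of the threads in $U$, so that $g \notin F$. Take a thread $(a'_n)$ of $M'$ with germ $\theta(g)$. The threads in $U'$ have their germs in $\theta(F)$, so $(a'_n)$ does not meet $U'$.

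By (c), (d) and Lemma \ref{lemma.germs}, every sufficiently large $N$ has the following properties for all $n \geq N$.
\begin{itemize}
\item The set $U \cap X_n$ consists of the $n$-th terms of fixed threads in $U$, one for each germ in $F$.
\item The only node of height $\xi$ in $U \cap B_n$ is $\lambda_n$.
\item Formula \eqref{eq.canonical} holds for these threads together with $(a_n)$, and for their images under $\vphi$ together with $(a'_n)$.
\end{itemize}
Add the points $a_n$, $n \geq N$, and put $\vphi(a_n) = a'_n$. By \eqref{eq.canonical}, the labels of all new simplices are constants. They are preserved, because $\theta$ preserves codes. The only node of $U$ whose map can be defined at $a_n$ is $\lambda_n$, and it sends $a_n$ to $a_{n+1}$. The same holds in $M'$. So we obtain a matching. No heights or nodes were added.

{\bf Step 4: adding an arbitrary point.} Let $a \in X_n^y$. By Step 1, we may assume that $y \in U$. Let $D$ be the smallest set that contains $a$ and is closed under the maps $\pi_\beta$, $\beta \in U$. Its points have height $y$ and lie in the layers $X_m$, $m \geq n$, with finitely many in each layer. By (d), $D$ is the union of a finite set and finitely many threads.

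Add tails of these threads by Step 3. Now $D \setminus U$ is finite. Add its points by Step 2, in order of decreasing layer. This is possible because Steps 2 and 3 add no nodes of height $y$, so that $D$ remains closed under the maps of $U$. Note that the only points added in this step belong to $D$, and that all added nodes are restrictions of old nodes.

{\bf Step 5: adding a first limit node to a tree.} Suppose that $n \in I(M)$, but that $U \cap B_n$ contains no limit node. Since $U$ contains the core, $M$ and $M'$ are of kind $2$. Take limit nodes $\eta$ and $\eta'$ in the $n$-th trees of $M$ and $M'$. Choose an infinite height $\delta < h(\eta)$ below all infinite heights of $U$, and similarly $\delta' < h(\eta')$ for $U'$. By Step 1, extend $\vphi$ with $\delta \mapsto \delta'$. There is still no limit node in $U \cap B_n$.

Add the node $\eta|\delta$ and map it to $\eta'|\delta'$. The heights of $U$ below $\delta$ are finite. So the restrictions of $\eta|\delta$ to these heights are restrictions of the constants $s_{n,k}$. The meet of $\eta|\delta$ with an old node $\gamma \in U \cap B_n$ equals $s_{n,k} \wedge \gamma$ for all large $k$. Finally, $U$ has no points of height $\delta$. The same statements hold in $M'$. So we obtain a matching whose domain contains a limit node of $B_n$.

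{\bf Step 6: adding an arbitrary node.} Let $\eta \in B_n$ have height $y$. By Steps 1 and 5, we may assume that $y \in U$, and that $U \cap B_n$ contains a limit node if $n \in I(M)$. We may also assume that $\eta \notin U$.

We claim that
$$\delta = \max \{ h(\eta \wedge \zeta) \mid \zeta \in U \cap B_n \}$$
exists, and that there is a finite set $G \subset U \cap B_n$ such that
\begin{equation}\label{eq.directions}
\text{every $\zeta \in U \cap B_n$ with $h(\zeta) > \delta$ has $h(\gamma \wedge \zeta) > \delta$ for some $\gamma \in G$.}
\end{equation}
If $n \in I(M)$, then by (b) all nodes of $U \cap B_n$ are restrictions of finitely many of them, and we take these as $G$. If $n \notin I(M)$, choose $k$ with $h(\eta \wedge s_{n,k}) < c_k$. By \eqref{eq.meet2}, $\eta \wedge s_{n,l}$ is the same for all $l \geq k$, so the maximum exists. Take $G = H \cap B_n$, together with one constant $s_{n,l}$ of height greater than $\delta$ when $\delta$ is finite. This proves the claim. Since $y \in U$ and $\eta \notin U$, we have $\delta < y$.

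Add $\delta$ by Step 1. Then $\beta = \eta|\delta$ belongs to $U$. There are finitely many heights $z \in (\delta,y]$ for which $P_z = U \cap X_n^z$ is non-empty. By Step 4, add all points of the sets $\pi_{\eta|z}(P_z)$. This adds no points to $X_n$. All added nodes are restrictions of old nodes, so $\delta$ is unchanged and \eqref{eq.directions} remains true.

Apply (E2) in $M'$ to $\vphi(\beta)$, $\vphi(y)$, $\vphi(G)$ and the legal partial maps $\vphi \circ \pi_{\eta|z} \circ \vphi^{-1}$ on the sets $\vphi(P_z)$. Let $\eta'$ be a witness. By \eqref{eq.directions} and \eqref{eq.meet2}, we have $h(\eta' \wedge \vphi(\zeta)) \leq \vphi(\delta)$ for all $\zeta \in U \cap B_n$. For all heights $z \in U$ with $\delta < z \leq y$, add the node $\eta|z$ and put
$$\vphi(\eta|z) = \eta'|\vphi(z) \; .$$
These nodes are new on both sides. Their meets with old nodes $\zeta$ and $\vphi(\zeta)$ are $\beta \wedge \zeta$ and $\vphi(\beta) \wedge \vphi(\zeta)$, respectively. By the choice of $\eta'$, their partial maps correspond on the points of $U$ and $U'$. So we obtain a matching with $\eta$ in its domain.
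\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.classification}]
The conditions are clearly necessary. Suppose that they hold. The isomorphism of the cores is a matching, and the inverse of a matching is a matching with respect to $\theta^{-1}$. Applying Lemma \ref{lemma.extension} alternately to $M$ and $M'$, we get an increasing sequence of matchings. Its union, together with a bijection between the spare elements, is an isomorphism.
\end{proof}

\begin{corollary}\label{cor.complete}
The theory $T$ is complete and has only countably many types.
\end{corollary}
\begin{proof}
Let $M$ be a countable model of $T$. By compactness, $M$ has a countable elementary extension with a limit node in every $B_n$, with infinitely many spare elements, and with an infinite height below all infinite heights of $M$. Iterate this and take the union. We get a countable elementary extension $M^*$ of kind $2$, with $I(M^*) = \N$ and infinitely many spare elements. By Theorem \ref{thm.classification}, the isomorphism type of $M^*$ does not depend on $M$. So all countable models of $T$ are elementarily equivalent, and all types of $T$ are realized in one countable model.
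\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $T$ be the theory of Section \ref{sec.theory}. By Corollary \ref{cor.complete}, it is complete and has countably many types. By Proposition \ref{prop.existence} and Theorem \ref{thm.classification}, the map $S \mapsto M_S$ reduces $\iso{\cK}$ to $\iso{T}$.

Let $M$ be a model of $T$ with universe $\N$. Its kind, its number of spare elements and the set $I(M)$ are Borel functions of $M$. Encode them by a single element $u(M) \in 2^\N$. The statements that a point lies on a thread, that two points determine the same germ, and that $f(\ba)(i) = m$ in \eqref{eq.canonical} are arithmetical in $M$. Enumerating the germs according to their least points, we get a Borel map $M \mapsto S(M)$. By Theorem \ref{thm.classification}, the map $M \mapsto (u(M),S(M))$ reduces $\iso{T}$ to $\Delta \times \iso{\cK}$.
\end{proof}

\section{Theories $T$ for which $\iso{T}$ lies between $\Delta$ and $\eqplus$}\label{sec.examples}

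For a countable group $\Gamma$, denote by $E(\Gamma)$ the orbit equivalence relation of the shift action of $\Gamma$ on $(2^\N)^\Gamma$, and by $F(\Gamma)$ its restriction to the free part. If $X \subset 2^\N$ is a Borel set with a Borel action of $\Gamma$, then $x \mapsto (\gamma^{-1} \cdot x)_{\gamma \in \Gamma}$ is an equivariant Borel embedding into the shift. So the orbit relation of every Borel action of $\Gamma$ reduces to $E(\Gamma)$, and that of every free Borel action reduces to $F(\Gamma)$.

Theorem \ref{thm.examples} follows by making suitable choices of $\Gamma$ in the next result.

\begin{theorem}\label{thm.groups}
Let $\Gamma$ be a countable group and let $E$ be either $E(\Gamma)$ or $F(\Gamma)$. There are complete first order theories $T$ and $T'$, in countable languages, such that
$$\iso{T} \sim_B E \qquad\text{and}\qquad \iso{T'} \sim_B E^\N \; .$$
\end{theorem}
\begin{proof}
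Identify the space of $E$ with a Borel set $X \subset 2^\N$. In a structure $S$ with unary predicates $P_i$, $i \in \N$, every element $a$ determines the sequence $x(a) \in 2^\N$ of truth values of the $P_i(a)$. Let $\cK$ be the class of countable structures in which $x(a) \in X$ for all $a$, and
$$x(a) \neq x(b) \quad\text{and}\quad x(a) \mathrel{E} x(b) \qquad\text{whenever}\;\; a \neq b \; .$$
This is a universal class. A member $S$ is determined up to isomorphism by the set $x(S)$, which can be any subset of an orbit. Sending $x \in X$ to an enumeration of its orbit, we get $E \leq_B \iso{\cK}$.

Conversely, let $\Gamma$ act diagonally on $X \times 2^\Gamma$, where $(g \cdot w)(\gamma) = w(g^{-1}\gamma)$. For a non-empty $S \in \cK$, put $x_S = x(0)$ and define $w_S \in 2^\Gamma$ by
$$w_S(\gamma) = 1 \quad\Longleftrightarrow\quad \gamma^{-1} \cdot x_S \in x(S) \; .$$
If $x(S) = x(S')$, then $x_{S'} = g \cdot x_S$ for some $g \in \Gamma$, and $w_{S'} = g \cdot w_S$. In the other direction, the set $x(S) = \{\gamma^{-1} \cdot x_S \mid w_S(\gamma) = 1\}$ depends only on the orbit of $(x_S,w_S)$. Send the empty structure to $(x_0,0)$ for some fixed $x_0 \in X$. We have reduced $\iso{\cK}$ to the orbit relation of $X \times 2^\Gamma$.

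So $\Delta \times \iso{\cK}$ reduces to the orbit relation of $2^\N \times X \times 2^\Gamma$, with the trivial action on the first factor. This action is free when the action on $X$ is free. Hence
\begin{equation}\label{eq.sandwich}
E \;\leq_B\; \iso{\cK} \;\leq_B\; \Delta \times \iso{\cK} \;\leq_B\; E \; ,
\end{equation}
and Theorem \ref{thm.main} provides $T$.

Add unary predicates $Q_m$, $m \in \N$, to the language. Let $\cK'$ be the class of countable structures that are partitioned by the $Q_m$ into members of $\cK$. This class is universal, and $\iso{\cK'} \sim_B (\iso{\cK})^\N \sim_B E^\N$. By \eqref{eq.sandwich}, we have $\Delta \leq_B E$ and thus $\Delta \times E^\N \leq_B E^\N$. Applying Theorem \ref{thm.main} to $\cK'$, we obtain $T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.examples}]
We have $E(\Z) \sim_B E_0$ and $E(\F_2) \sim_B E_\infty$ by \cite{DJK}, and $F(\F_2) \sim_B E_{\infty T}$ by \cite{JKL}. So the first statement follows from Theorem \ref{thm.groups}.

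For the second statement, we use the following consequence of Popa's cocycle superrigidity theorem \cite{Po}, due to Thomas \cite[Section 3]{Th}. Let $\Gamma = \SL(3,\Z) \times \Sigma$, with $\Sigma$ countable. If the orbit relation of $\Gamma$ on the free part of $2^\Gamma$ is Borel reducible to the orbit relation of a free Borel action of a countable group $\Lambda$, then there is a homomorphism $\Gamma \to \Lambda$ with finite kernel.

As in \cite{Th}, associate with every set $P$ of prime numbers the group
$$\Gamma_P = \SL(3,\Z) \times \bigoplus_{p \in P} \; \bigoplus_{i \in \N} \Z/p\Z \; .$$
Suppose that $F(\Gamma_P) \leq_B F(\Gamma_Q)$ and let $p \in P$. By the result just quoted, $\Gamma_Q$ contains an infinite subgroup of exponent $p$. Since $\SL(3,\Z)$ is virtually torsion-free, this forces $p \in Q$. Take continuum many sets $P$ that are pairwise incomparable under inclusion. The relations $F(\Gamma_P)$ are then pairwise incomparable under $\leq_B$. By Theorem \ref{thm.groups}, each of them is Borel bireducible with the isomorphism relation of a complete first order theory.
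\end{proof}

\end{document}
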